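# Cutoff for random transpositions on every transitive graph, and Oliveira's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place $n$ distinct cards on the vertices of a weighted graph, and swap the cards on each edge at a rate equal to its weight. We prove that this shuffle, the interchange process, has total variation cutoff on every sequence of vertex-transitive graphs. For unweighted transitive graphs other than bounded-degree expanders, we identify the cutoff time from the spectrum of the graph. This covers tori of every dimension and the hypercube. We also prove Oliveira's conjecture: on every weighted graph, any number of labelled cards mix as fast as the same number of independent walkers, up to an absolute constant.

## 1. Introduction

### 1.1 Setting

Let $w_{xy}=w_{yx}\ge0$ be the weights of a connected graph on $V=\{1,\dots,n\}$, $n\ge2$. Its Laplacian $\Delta$ has eigenvalues $0=\gamma_0<\gamma_1\le\dots\le\gamma_{n-1}$. Write $\gamma=\gamma_1$ and $p_t=e^{-t\Delta}$.

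The interchange process $(\pi_t)$ is the random walk on $S_n$ started at the identity with generator $-L_w$, where
$$L=L_w=\sum_{x<y}w_{xy}\,(1-(xy)).$$
Let $d(t)$ be its total variation distance from the uniform law, and put $t_{\rm mix}(\varepsilon)=\inf\{t:d(t)\le\varepsilon\}$. A sequence of graphs with $n\to\infty$ has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$.

Define $Z$ and $t_*$ by
$$Z(t)=\sum_{j\ge1}e^{-t\gamma_j},\qquad nZ(2t_*)=1 .$$
Then $\frac{\log n}{2\gamma}\le t_*\le\frac{\log n}{\gamma}$.

### 1.2 Previous results

Diaconis and Shahshahani [DS] proved cutoff on the complete graph. Berestycki, Schramm and Zeitouni [BSZ] extended this to uniform random $k$-cycles. Walks driven by a conjugacy class with $\Theta(n)$ fixed points are now understood down to the cutoff profile; see Teyssier [T] and the references there. These results all rest on conjugacy invariance. Without it, the best results were the following.

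* **Cutoff for the full deck** was known on special graphs, notably the star, the path (Lacoin [La]; Tang and Yang [TY] with conductances) and the cycle (Defant [D]). On the hypercube the order of the mixing time was known (Hermon and Salez [HS]).
* **Cutoff for unlabelled particles**, that is, for the exclusion process, was proved on tori and graphs of moderate growth by Hermon, Kozma and Salez [HKS], and on tori by Chen [C]. The hypercube and expanders are left open in [HKS].
* **General graphs.** Caputo, Liggett and Richthammer [CLR] proved that $L$ has spectral gap $\gamma$. Oliveira [O] conjectured that the process mixes as fast as independent walkers. For the full deck this means $t_{\rm mix}=O(\gamma^{-1}\log n)$. Partial results are in [AK, HP, HS]. The best general bound was $O(\gamma^{-1}\log^2n)$ (Alon [A], using [HKS]). Alon also proved $O(\gamma^{-1}\log n)$ for exclusion, and Theorem A below for partitions with $\lambda_1\ge n/2$.

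### 1.3 Results

For a partition $\lambda\vdash n$, let $e_w(\lambda)$ be the least eigenvalue of $L_w$ on the irreducible representation $V_\lambda$.

**Theorem A.** *There is an absolute constant $c>0$ such that, for every weighted graph and every $\lambda\vdash n$,*
$$e_w(\lambda)\ge c\gamma\,(n-\lambda_1).$$
*Consequently $L_w\ge\frac{c\gamma}{2n}L_{K_n}$ in every representation.*

Up to the constant, this is the optimal form of the comparison with the complete graph studied in [AK, HS]. The letter $c$ always denotes this constant.

**Theorem B (Oliveira's conjecture).** *There is an absolute constant $C$ such that the following holds on every weighted graph and for every $k\le n$. The mixing time of $k$ labelled cards is at most $C$ times that of $k$ independent random walks, both measured from the worst start at distance $1/4$. For the full deck, $t_{\rm mix}(1/4)\le C\gamma^{-1}\log n$.*

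Call a sequence of graphs *homogeneous* if there is $K=n^{o(1)}\ge1$ such that
$$\frac{1+Z(t)}{K}\le np_t(x,x)\le1+KZ(t)\qquad(x\in V,\ t\le t_*).$$
Vertex-transitive weighted graphs satisfy this with $K=1$.

Call the sequence *diffuse* if, for each fixed $\eta>0$, we can write $p_{\eta/\gamma}=bI+A$, where $b\ge0$ is a scalar, $A$ has nonnegative entries, and $\max_{x,y}A_{xy}\to0$.

**Theorem C.** *The interchange process has cutoff on every homogeneous sequence, and in particular on every sequence of vertex-transitive weighted graphs. If the sequence is also diffuse, then $t_{\rm mix}(\varepsilon)\sim t_*$ for every $\varepsilon\in(0,1)$.*

**Theorem D.** *For each $\varepsilon>0$ there is $\rho>0$ such that, on every weighted graph,*
$$e_w(\lambda)\ge(1-\varepsilon)\gamma(n-\lambda_1)\quad\text{whenever }n-\lambda_1\le\rho n .$$
*On every sequence of vertex-transitive weighted graphs, the exclusion process with $m$ particles has cutoff at $\frac{\log n}{2\gamma}$, provided $\min(m,n-m)=n^{1-o(1)}$.*

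On bounded-degree expanders, Theorem C proves cutoff but locates it only between $(1-o(1))t_*$ and $O(t_*)$. We make no claim about cutoff windows or profiles.

### 1.4 Examples

Take unit edge weights. If the graph is $r$-regular, the event that a walk jumps at least once and ends at a given vertex has probability at most $1/r$. So $r\to\infty$ implies diffuseness.

So does $\gamma\to0$, without regularity. Indeed, $p_t(x,\cdot)$ has Dirichlet energy at most $1/t$, so it varies by at most $t^{-1/2}$ across each edge. Summing it over a connected $m$-set containing $y$ gives $p_t(x,y)\le1/m+mt^{-1/2}$ for every $m\le n$.

Thus unweighted transitive graphs have cutoff at $t_*$ whenever $r+1/\gamma\to\infty$. Some cutoff times are listed below.

| Graph | Cutoff time |
|---|---|
| Torus $\mathbb Z_N^d$, whenever $n=N^d\to\infty$ | $\log n/(2\gamma)$ |
| Torus $\mathbb Z_N^d$, $d$ fixed | $dN^2\log N/(8\pi^2)$ |
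| Hypercube $\{0,1\}^d$ | $(d\log2)/4$ |
| Box $\{1,\dots,N\}^d$, $d$ fixed | $dN^2\log N/(2\pi^2)$ |
| Complete graph (recovering [DS]) | $(\log n)/n$ |

For the product graphs, $1+Z=(1+Z_1)^d$, where the one-dimensional factor satisfies $Z_1(t)=O(e^{-\gamma t})$ for $\gamma t\ge1$. The box is homogeneous with $K=2^d$, by its cosine eigenbasis and comparison with $\mathbb Z_{2N}^d$.

### 1.5 Method

We call $n-\lambda_1$ the *level* of $V_\lambda$. Section 3 proves Theorem A by mapping representations with short rows and columns, nonlinearly, into representations with a long first row. Section 5 shows that on every graph the levels up to $\rho n$ relax essentially as fast as they would for independent walkers. The higher levels are handled by a trace bound in the diffuse case (Section 6), and by concentration of measure otherwise (Section 7).

## 2. Preliminaries

Let $J$ be the $n\times n$ matrix with all entries $1/n$. For a symmetric nonnegative matrix $P$, define $L_P$ and $e_P$ using its off-diagonal entries as weights. We use the following consequence of the octopus inequality of [CLR], due to Hermon, Kozma and Salez [HKS, Proposition 3]. In every representation,
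$$L_{p_\tau}\le\tau L_w\qquad(\tau\ge0).\tag{1}$$

### 2.1 Levels

All representations are real and orthogonal. Let $d_\lambda=\dim V_\lambda$, and let $\Pi_k$ be the projection onto level $k$. For $D\subset V$, let $E_D$ be the average over the subgroup $S_D$.

By the branching rule, if $|D|=n-m$ then $\dim V_\lambda^{S_D}$ is the number of standard tableaux of shape $\lambda/(n-m)$. It is nonzero exactly when $\lambda$ has level at most $m$. In that case the spaces $V_\lambda^{S_D}$ span $V_\lambda$ as $D$ varies, so $d_\lambda\le\binom nm\dim V_\lambda^{S_D}$.

The operator $\sum_{|D|=n-m}E_D$ is central. Taking its trace on each $V_\lambda$ therefore gives
$$\Pi_{\le m}\le\sum_{|D|=n-m}E_D.\tag{2}$$
For $\lambda=(n-k,\mu)$ we also get $d_\lambda\le\binom nkd_\mu$. Hence level $k$ of the regular representation has dimension at most $\binom nk^2k!\le n^{2k}/k!$.

Let $\mathcal H_k\subset\ell^2(V^k)$ consist of the functions that vanish on tuples with a repeated entry and sum to zero in each coordinate. The space of functions on injective $k$-tuples contains $V_{(n-k,\mu)}$ with multiplicity $d_\mu$. All these copies lie in $\mathcal H_k$, because summing out a coordinate maps into a representation with no level $k$.

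Let $f_t$ be the density of $\pi_t$. Norms of densities are always taken with respect to the uniform probability measure. Plancherel's formula gives $\|f_t\|_2^2=\operatorname{Tr}_{\ell^2(S_n)}e^{-2tL}$ and
$$\|\Pi_kf_t\|_2^2=\sum_{\lambda_1=n-k}d_\lambda\operatorname{Tr}_{V_\lambda}e^{-2tL}\le\binom nk\operatorname{Tr}_{\mathcal H_k}e^{-2tL}.\tag{3}$$

### 2.2 Two product inequalities

Part (a) below is a finite-time version of an inequality of Carlen, Lieb and Loss [CLL]. Part (b) is Liggett's inequality [Li].

**Lemma 1.** *Let $X_i(t)$ be the positions of cards started at distinct vertices $x_i$. For nonnegative functions $\varphi_i,\varphi$ on $V$:*

(a) $\mathbb E\prod_i\varphi_i(X_i(t))^{1/2}\le\prod_i(p_t\varphi_i)(x_i)^{1/2}$;

(b) $\mathbb E\prod_i\varphi(X_i(t))\le\prod_i(p_t\varphi)(x_i)$.

*Proof.* We may assume the functions are positive. Put $u_i(s,\cdot)=p_{t-s}\varphi_i$ and $M_s=\prod_iu_i(s,X_i(s))^\theta$. The drift of $M_s$ is
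$$M_s\sum_ew_e\big[(a_eb_e)^\theta-1-\theta(a_e-1)-\theta(b_e-1)\big].$$
Here $a_e,b_e$ are the factors by which a swap on $e$ changes the $u_i$ of the cards at its two endpoints. The factor is $1$ for an untracked card.

For $\theta=1/2$ the bracket is nonpositive by the AM–GM inequality. For $\theta=1$ it equals $(a_e-1)(b_e-1)$. If all the $\varphi_i$ coincide, this is nonpositive, since either $a_eb_e=1$ or one of the factors is $1$. In both cases $M$ is a supermartingale. ∎

By (b) and time reversal, for all $S,Y\subset V$,
$$\mathbb P(Y\subset\pi_tS)\le\prod_{y\in Y}\mathbb P(y\in\pi_tS).\tag{4}$$

## 3. Proof of Theorem A

Fix $\delta=1/300$, $r=\delta/4$ and $\tau=\gamma^{-1}\log(1/r)$. The matrix $P=p_\tau$ satisfies $J\le P\le J+rI$ as quadratic forms. By (1), it suffices to prove
$$e_P(\lambda)\ge\delta^2k/4,\qquad k=n-\lambda_1\ge1.\tag{5}$$

**Case 1: $\lambda_1\ge\delta n$.** This case is essentially the argument of [A]. Take a unit vector $F\in\mathcal H_k$. Swaps between two occupied vertices contribute nonnegatively to the energy, so
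$$\langle F,L_PF\rangle\ge\sum_{\mathbf x}\sum_i\sum_{y\notin\mathbf x}P(x_i,y)F(\mathbf x)\big(F(\mathbf x)-F(\mathbf x^{i\to y})\big).$$
If $S$ is the set of entries of an injective tuple $\mathbf x$, then
$$\sum_i\sum_{y\notin S}P(x_i,y)=k-\langle1_S,P1_S\rangle\ge k-k^2/n-rk.$$
Let $P_i$ denote $P$ acting on coordinate $i$. Since $F$ vanishes on repeated entries, the subtracted terms total at most $\sum_i\langle F,P_iF\rangle$. Since $F$ has zero coordinate sums, this is at most $rk$. Hence
$$e_P(\lambda)\ge k(1-k/n-2r)\ge\delta k/2.\tag{6}$$

**Case 2: the first column has length $m\ge\delta n$.** Here $m\ge2$. The restriction of $V_\lambda$ to $S_m$ contains the sign representation. So $V_\lambda$ embeds in a representation induced from $S_m\times S_{n-m}$, of the form $\bigoplus_{|B|=m}W_B$, in which transpositions inside $B$ act on $W_B$ by $-1$.

Thus $1-(xy)$ dominates twice the projection onto $\bigoplus_{B\ni x,y}W_B$. Therefore
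$$e_P(\lambda)\ge\min_{|B|=m}\sum_{x\ne y\in B}P_{xy}\ge\frac{m^2}n-m\Big(\frac1n+r\Big)\ge m\Big(\frac\delta2-r\Big)\ge\frac{\delta^2n}4.$$

**Case 3: the first row and the first column are both shorter than $\delta n$.** We compare dimensions under a Young subgroup, a device I recall from recent work of OpenAI on the Thorp shuffle, and combine it with a matrix absolute value.

*Splitting the diagram.* The principal hooks of $\lambda$ have sizes $h_1>h_2>\cdots$, all less than $2\delta n$. Choose the least $Q$ such that $m=h_1+\dots+h_Q\ge\delta n$. Then $m<3\delta n$.

Let $\nu\vdash m$ be the union of the first $Q$ hooks. The remaining boxes form a translate of a diagram $\mu\vdash n-m$. Hence the restriction of $V_\lambda$ to $S_m\times S_{n-m}$ contains $V_\nu\otimes V_\mu$.

A standard tableau of shape $\nu$ is determined by the arm or leg containing each entry. So $d_\nu\le(2Q)^m\le(2Q)^{n/2}$.

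Every hook of a diagram $\kappa\subset\mu$ has size at most $h_{Q+1}\le m/Q$. If $|\kappa|\ge n/2$, the hook formula gives
$$d_\kappa\ge\Big(\frac{Q|\kappa|}{em}\Big)^{|\kappa|}\ge\Big(\frac Q{6e\delta}\Big)^{n/2}=:d_0.$$
In particular,
$$2^nd_\nu/d_0\le(48e\delta)^{n/2}\le1/2.\tag{7}$$

*Taking an absolute value.* By Frobenius reciprocity, $V_\lambda$ embeds in the space of functions $F:S_n\to\operatorname{Hom}(V_\mu,V_\nu)$ satisfying
$$F(g\cdot(\sigma_1,\sigma_2))=\sigma_1^{-1}F(g)\,\sigma_2,\qquad(\sigma_1,\sigma_2)\in S_m\times S_{n-m}.$$
Here $S_n$ acts by left translation, and $\|F\|^2=\sum_g\|F(g)\|_{\rm HS}^2$. Choose a unit vector $F$ with $\langle F,L_PF\rangle=e_P(\lambda)$, and define
$$\Psi(g)=|F(g)|=\big(F(g)^{\mathsf T}F(g)\big)^{1/2}\in\operatorname{End}(V_\mu).$$

Then $\|\Psi\|=1$, each $\Psi(g)$ has rank at most $d_\nu$, and $\Psi(g\cdot(\sigma_1,\sigma_2))=\sigma_2^{-1}\Psi(g)\sigma_2$. So $\Psi$ belongs to
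$$W=\operatorname{Ind}_{S_m\times S_{n-m}}^{S_n}\big(\mathbf 1\otimes\operatorname{End}V_\mu\big).$$
Every constituent of $W$ has a nonzero $S_m$-fixed vector. Its first row therefore has length at least $m\ge\delta n$, and Case 1 applies to it.

The Araki–Yamagami inequality [AY] states that $\||A|-|B|\|_{\rm HS}\le\sqrt2\|A-B\|_{\rm HS}$. (Rectangular matrices may be padded with zeros.) Since $\langle F,(1-(xy))F\rangle=\frac12\|F-(xy)F\|^2$, it yields
$$\langle\Psi,L_P\Psi\rangle\le2e_P(\lambda).\tag{8}$$

*Low rank forces high level.* Let $j=\lfloor n/4\rfloor$. Take $|D|=n-j$ and put $X=E_D\Psi$.

Fix $g$ and let $B=g^{-1}D\cap\{m+1,\dots,n\}$, so that $|B|\ge n/2$. For $\sigma\in S_B$ we have $g\sigma g^{-1}\in S_D$. Hence
$$X(g)=X(g\sigma)=\sigma^{-1}X(g)\sigma.$$
Every eigenspace of $X(g)^{\mathsf T}X(g)$ is therefore an $S_B$-submodule of $V_\mu$, and has dimension at least $d_0$. It follows that $\|X(g)\|_{\rm op}\le d_0^{-1/2}\|X(g)\|_{\rm HS}$.

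On the other hand, the trace norm of $\Psi(g)$ is at most $d_\nu^{1/2}\|\Psi(g)\|_{\rm HS}$. So
$$\|X\|^2=\langle X,\Psi\rangle\le(d_\nu/d_0)^{1/2}\|X\|.$$
By (2) and (7), $\|\Pi_{\le j}\Psi\|^2\le2^nd_\nu/d_0\le1/2$.

At least half of the squared norm of $\Psi$ thus lies at levels above $n/4$. By (6), $\langle\Psi,L_P\Psi\rangle\ge\delta n/16$. Now (8) gives $e_P(\lambda)\ge\delta n/32$, which proves (5).

Finally, a representation of level $k$ embeds in the functions on injective $k$-tuples. At most $kn$ transpositions move a given tuple, so $L_{K_n}\le2kn$ there. This gives the second assertion. ∎

## 4. Proof of Theorem B

By Theorem A and (3),
$$\|f_t-1\|_2^2\le\sum_{k\ge1}n^{2k}e^{-2c\gamma kt}\le2n^{-4}\qquad\text{for }t\ge\frac{3\log n}{c\gamma}.\tag{9}$$
This proves the bound for the full deck.

Now let $t_0$ be the mixing time of $k$ independent walkers. Let $d_1(t)$ be the worst-case distance from equilibrium of one walker.

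Start all $k$ walkers at one vertex. Let $\alpha$ be the Hellinger affinity between the law of one walker at time $t_0$ and the uniform law. Affinity is multiplicative, and $1-\text{affinity}\le{\rm TV}\le\sqrt{1-\text{affinity}^2}$. Hence $\alpha^k\ge3/4$, and so $d_1(t_0)\le k^{-1/2}$. Since also $d_1(t_0)\le1/4$,
$$e^{-\gamma t_0}\le2d_1(t_0)\le\min(1/2,\,2k^{-1/2})\le(2k)^{-1/8}.\tag{10}$$
If $n<1000k^3$, then $\log n\le10\log(2k)\le80\gamma t_0$, and (9) finishes the proof. Assume from now on that $n\ge1000k^3$.

Start the $k$ cards on a set $S$, and run for time $t_1=56t_0$. By submultiplicativity, $d_1(t_1)\le1/(100k)$. Call $y$ *bad* if $\mathbb P(y\in\pi_{t_1}S)>2k/n$. The expected number of cards on bad vertices is at most $2kd_1(t_1)\le0.02$.

Let $\xi$ be the law of the $k$-tuple at time $t_1$, restricted to the event that no card is on a bad vertex. Write $a\ge0.98$ for its mass and $f$ for its density. By (4), for every set $I$ of labels,
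$$\xi(\mathbf x_I=\mathbf y_I)\le(2k/n)^{|I|}.\tag{11}$$

Put $m=\lceil n/(1000k^2)\rceil\ge k$ and $\theta=m/n\le1/(500k^2)$. Let $N$ be the average of $E_D$ over $|D|=n-m$. On $V_\lambda$, where $\lambda=(n-j,\mu)$ and $j\le k$, it acts by the scalar
$$\binom mj\frac{d_\mu}{d_\lambda}\ge\binom mj\Big/\binom nj\ge(\theta/e)^j.$$
Choose $s$ with $e^{-2c\gamma s}=\theta/e$. By (10), $s=O(t_0)$. Theorem A gives
$$\|e^{-sL}f\|_2^2\le\langle f,Nf\rangle\le a\|Nf\|_\infty.$$

To bound $N\xi(\mathbf y)$, condition on $D$ and set $I=\{i:y_i\notin D\}$. The cards in $I$ must already be at $\mathbf y_I$. The shuffle of $D$ sends the others to their targets with probability at most $(n-2m)^{-(k-|I|)}$. A given $I$ occurs with probability at most $\theta^{|I|}$. Summing over $I$ and using (11),
$$\|Nf\|_\infty\le\Big(\frac1{1-2\theta}+2k\theta\Big)^k\le e^{5k^2\theta}\le1.011.$$
Hence $\|e^{-sL}f-a\|_2^2\le a(1.011-a)\le0.031$. The distance at time $t_1+s$ is at most $0.02+\frac12\sqrt{0.031}<1/4$. ∎

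## 5. Sharp estimates at low levels

In this section $\|\cdot\|_q$ denotes the Schatten norm of a matrix. For even $q$ it is monotone under entrywise domination: $|G|\le G'$ entrywise implies $\|G\|_q\le\|G'\|_q$.

**Proposition 2.** *For $T>0$ and $M\ge2$ there is $\rho=\rho(T,M)>0$ with the following property. Suppose $\sum_yw_{xy}\le1$ for all $x$. Let $q$ be an even integer with $n\le M^q$, and put $z=\max\{Z(qT)^{1/q},1/M\}$. Then*
$$\operatorname{Tr}_{\mathcal H_k}e^{-qTL}\le k!\,(25z)^{qk}\qquad(1\le k\le\rho n).$$

The constant $25$ does not depend on $T$, so it becomes negligible for large $T$.

*Proof.* **Step 1: expansion.** Let $\omega_0,\omega_1,\dots,\omega_k$ be independent copies of the Poisson process of edge rings on $[0,T]$. Given $\mathbf x\in V^k$, let $X_i$ be the path from $x_i$ driven by $\omega_0$, and let $Y_i$ be the path from $x_i$ driven by $\omega_i$.

For $A\subset\{1,\dots,k\}$, define a signed kernel on $V^A$ by
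$$K^A(\mathbf x,\cdot)=\mathbb E\bigotimes_{i\in A}\big(\delta_{X_i(T)}-\delta_{Y_i(T)}\big).$$
Expanding $\delta_X=\delta_Y+(\delta_X-\delta_Y)$ gives, on $\ell^2(V^k)$,
$$e^{-TL}=\sum_AK^A\otimes p_T^{\otimes A^c}.$$
Let $\widetilde K^A$ be $K^A$ with rows and columns restricted to injective tuples. We will show that
$$\|\widetilde K^A\|_q\le a!^{1/q}(24z)^a,\qquad 1\le a=|A|\le\rho n.\tag{12}$$

This suffices. On compressing to $\mathcal H_k$ we may replace $K^A$ by $\widetilde K^A$, and each factor $p_T$ by $p_T-J$. Since $\|p_T-J\|_q\le z$, summing over $A$ bounds the norm of the compression by $k!^{1/q}(25z)^k$.

From now on, particles are elements of $A$.

**Step 2: cancellation.** Let $R_i$ be the set of pairs $(e,s)$, $s\le T$, such that the edge $e$ contains $X_i(s-)$ or $Y_i(s-)$. Call $i$ *free* if no ring of $\omega_0\cup\omega_i$ lies in $R_i\cap R_j$ for any $j\ne i$.

Let $\Phi_i$ exchange the rings of $\omega_0$ and $\omega_i$ inside $R_i$. It exchanges the paths $X_i$ and $Y_i$, so it preserves $R_i$ and is an involution. It also preserves the probability law. Indeed, given $\omega_0\cup\omega_i$, all assignments of these rings to the two processes are equally likely, and $\Phi_i$ permutes the assignments.

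If $i$ is free, $\Phi_i$ changes no ring in any $R_j$ with $j\ne i$. It therefore preserves all other paths, all the regions $R_j$, and the set of free particles. Applying $\Phi_i$ for the least free $i$ reverses the sign of the tensor defining $K^A$. So only outcomes with no free particle contribute.

For $B\subset A$, let $\mathbf U^B$ have coordinates $X_i(T)$ for $i\in B$ and $Y_i(T)$ otherwise. We have shown that
$$|K^A(\mathbf x,\mathbf y)|\le\sum_{B\subset A}\mathbb P_{\mathbf x}(\mathbf U^B=\mathbf y,\ \text{no particle is free}).\tag{13}$$

**Step 3: uniformly placed particles are usually free.** Put $\psi(\mathbf x)=\mathbb P_{\mathbf x}(\text{no particle is free})$ and $\zeta=4\sqrt{(6T+1)\rho}$. Take $\rho$ small enough that $\zeta\le1$. Fix the coordinates outside a set $D\subset A$, and let those in $D$ be independent and uniform. We claim that
$$\mathbb E\,\psi(\mathbf x)\le\zeta^{|D|}.\tag{14}$$

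Say that $i\ne j$ *touch* if a ring of $\omega_0\cup\omega_i\cup\omega_j$ lies in $R_i\cap R_j$. If no particle is free, the touching graph has no isolated vertex. Two-colour a spanning forest of it. This gives $D'\subset D$ with $|D'|\ge|D|/2$ such that each $i\in D'$ touches a particle outside $D'$.

Fix $D'$, and condition on $\omega_0$ and on $(x_j,\omega_j)_{j\notin D'}$. Let
$$R=\bigcup_{j\notin D'}R_j,\qquad N=|\omega_0\cap R|+\sum_{j\notin D'}|\omega_j\cap R_j|.$$
The events that $i$ touches a particle outside $D'$, for $i\in D'$, are now independent. Each requires $R_i$ to contain one of these $N$ rings or a ring of $\omega_i\cap R$. The conditional mean of $|\omega_i\cap R|$ is at most $2aT$.

Given $\omega_i$ as well, each of $X_i(s-)$ and $Y_i(s-)$ is uniform, being the image of $x_i$ under a bijection. So a given ring lies in $R_i$ with probability at most $4/n$. Each event therefore has conditional probability at most $4(N+2aT)/n$.

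The rings counted by $N$ arrive one at a time, at rate at most $4a$. So $N$ is dominated by a Poisson variable of mean $4aT$. A Poisson variable $N'$ of mean $u$ has $L^\ell$ norm at most $u+\ell$, by induction from $\mathbb EN'^{\,\ell}=u\,\mathbb E(N'+1)^{\ell-1}$.

The probability for our fixed $D'$ is thus at most $(4(6T+1)\rho)^{|D'|}\le(\zeta/2)^{|D|}$. Summing over $D'$ proves (14).

**Step 4: uncrowded rows.** Let $\mathcal C=\{\mathbf x\in V^A:\psi(\mathbf x)>M^{-4a}\}$. This set is invariant under permuting coordinates.

The rows of (13) outside $\mathcal C$ have sums at most $2^aM^{-4a}$. The column sums are at most $2^a$, because the kernel of each $\mathbf U^B$ is doubly stochastic. By the Schur test, this part of the matrix has operator norm at most $2^aM^{-2a}$. Its Schatten norm is therefore at most
$$n^{a/q}\,2^aM^{-2a}\le(2z)^a.\tag{15}$$

**Step 5: crowded rows.** On injective tuples, the remaining rows are dominated by
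$$G(\mathbf x,\mathbf y)=1_{\mathcal C}(\mathbf x)\sum_B\mathbb P_{\mathbf x}(\mathbf U^B=\mathbf y).$$
This kernel is invariant under simultaneous relabelling. It therefore induces a kernel $\bar G(S,S')$ on $a$-sets, by summing over the orderings of $S'$. Projecting closed walks on tuples to closed walks on sets gives $\|G\|_q^q\le a!\,\|\bar G\|_q^q$.

Apply Lemma 1(b) with a function $\varphi$ that is positive on $S'$ and zero elsewhere. For $\mathbf x$ an ordering of $S$, we get
$$\mathbb P_{\mathbf x}(\mathbf U^B\text{ is an ordering of }S')\le\inf_\varphi\frac{\prod_{x\in S}(p_T\varphi)(x)}{\prod_{y\in S'}\varphi(y)}\le e^a\operatorname{per}p_T[S,S'].$$
The last step is the van der Waerden inequality in Gurvits's form [G]: for any nonnegative $a\times a$ matrix, this infimum is at most $a^a/a!$ times the permanent.

The matrix $1_{\mathcal C}(S)\operatorname{per}p_T[S,S']$ is the compression of $1_{\mathcal C}p_T^{\otimes A}$ to the orthonormal vectors $a!^{-1/2}\sum_{\mathbf x\text{ ordering }S}\delta_{\mathbf x}$. Hence
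$$\|G\|_q\le a!^{1/q}(2e)^a\,\|1_{\mathcal C}p_T^{\otimes A}\|_q.\tag{16}$$

Expanding $p_T=J+(p_T-J)$ gives
$$\|1_{\mathcal C}p_T^{\otimes A}\|_q\le\sum_{D\subset A}\|1_{\mathcal C}(J^{\otimes D}\otimes I)\|_{\rm op}\,z^{a-|D|}.$$
The square of this operator norm is the largest probability of $\mathcal C$ when the coordinates in $D$ are uniform and the others are fixed. By (14) and Markov's inequality, it is at most
$$\min(1,M^{4a}\zeta^{|D|})\le(M^{4a}\zeta^{|D|})^\theta\qquad(0<\theta\le1).$$
Choose $\theta$ with $M^{4\theta}=4$. Then take $\rho$ so small that $\zeta^\theta\le M^{-2}$. The operator norm is now at most $2^az^{|D|}$, so the sum is at most $(4z)^a$.

Together with (15), (16) and $2+8e<24$, this proves (12). ∎

**Corollary 3.** *Fix $\varepsilon\in(0,1)$, and put*
$$t_\varepsilon=(1+\varepsilon)t_*,\qquad\eta=\varepsilon/10,\qquad\tau=\eta/\gamma,\qquad\beta=2t_\varepsilon/\tau.$$
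*Let $\widetilde Z(u)=\operatorname{Tr}e^{-u(I-p_\tau)}-1$. There is $\rho=\rho(\varepsilon)>0$ such that, uniformly over all weighted graphs as $n\to\infty$,*
$$\sum_{1\le k\le\rho n}\|\Pi_kf_{t_\varepsilon}\|_2^2\to0.$$
*Moreover, $\widetilde Z(\beta)\le2/n$ for large $n$.*

*Proof.* We have $\eta^{-1}\log n\le\beta\le4\eta^{-1}\log n$. Fix $T$ with $25^{4/(\eta T)}\le e^{\varepsilon/4}$, and let $M=\max(2,e^{4\eta T})$. Let $q$ be the largest even integer with $qT\le\beta$. Then $25^q\le n^{\varepsilon/4}$, and $M^q\ge n^2$ for large $n$.

Now $1-e^{-\tau\gamma_j}\ge(1-2\eta)\tau\min(\gamma_j,4\gamma)$, and $(1-2\eta)\tau qT\ge(2+\varepsilon)t_*$ for large $n$. Since $\gamma t_*\ge\frac12\log n$,
$$\widetilde Z(\beta)\le\widetilde Z(qT)\le Z((2+\varepsilon)t_*)+ne^{-8\gamma t_*}\le2n^{-1-\varepsilon/2}.$$

Apply Proposition 2 to the weights $p_\tau$, whose Laplacian is $I-p_\tau$. Here $z^q\le2n^{-1-\varepsilon/2}$. By (1), $2t_\varepsilon L_w\ge qTL_{p_\tau}$. So (3) gives, for $k\le\rho n$,
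$$\|\Pi_kf_{t_\varepsilon}\|_2^2\le\binom nkk!\,(25z)^{qk}\le(2n^{-\varepsilon/4})^k.\qquad∎$$

## 6. A trace bound for diffuse graphs

**Proposition 4.** *Let $P=bI+A$ be symmetric and stochastic, where $b\ge0$ and $0\le A_{xy}\le\alpha=o(1)$. If $0<\beta=O(\log n)$, then*
$$\operatorname{Tr}_{\ell^2(S_n)}e^{-\beta L_P}\le n^{o(n)}\big(\operatorname{Tr}e^{-\beta(I-P)/2}\big)^n.$$

We need two lemmas. Write $s_j$ for the $j$th largest singular value. For $U\subset V$, write $1_U$ also for the coordinate projection, and put $A_U=1_UA1_U$. The first lemma follows the random restriction method of Bourgain and Tzafriri [BT].

**Lemma 5.** *Fix $\eta>0$. To each $U\subset V$, with $|U|=vn$, one can assign $U'\subset U$ so that*
$$s_j(A_{U'})\le v\,s_j(A)+3\eta\quad\text{for all }j,$$
*and so that $\mathbb E|U\setminus U'|=o(n)$ when $U$ is uniform of a given size. The error term is uniform in the size.*

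*Proof.* Let $E=A(1_U-vI)A$, and put $\|E\|_{\infty\to1}=\max_{g,h\in[-1,1]^n}\langle g,Eh\rangle$.

Suppose first that $U$ contains each vertex independently with probability $v$. Let $\xi$ be a vector of independent signs. Polarization, symmetrization and the contraction principle [LT, Theorem 4.12], applied to $u\mapsto u^2$ on $[-1,1]$, give
$$\mathbb E\|E\|_{\infty\to1}\le4\,\mathbb E\max_g\Big|\sum_x\xi_x(Ag)(x)^2\Big|\le16\,\mathbb E\sum_x|(A\xi)(x)|\le16n\sqrt\alpha.$$
A uniform set of size $vn$ can be coupled to this $U$ with expected symmetric difference at most $\sqrt n$. Changing one vertex changes the norm by at most $1$. So $\mathbb E\|E\|_{\infty\to1}=o(n)$ for sets of fixed size too.

Semidefinite duality and Grothendieck's inequality [P] give a nonnegative diagonal matrix $\Lambda\ge E$ with
$$\operatorname{Tr}\Lambda=\max\{\operatorname{Tr}(EX):X\ge0,\ X_{xx}\le1\}\le2\|E\|_{\infty\to1}.$$
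Let $B=\{x:\Lambda_{xx}>\eta^2\}$ and
$$U'=\Big\{x\in U\setminus B:\sum_{y\in B}A_{xy}\le\eta^2\Big\}.$$
Then $\mathbb E|B|=o(n)$ and $|U\setminus U'|\le(1+\eta^{-2})|B|$.

For $g$ vanishing on $B$, the inequality $E\le\Lambda$ gives $\|1_UAg\|\le\sqrt v\|Ag\|+\eta\|g\|$. The Schur test gives $\|1_{U'}A1_B\|_{\rm op}\le\eta$. By the minimax principle,
$$s_j(A_{U'})\le\sqrt v\,s_j(A1_{U'})+\eta,$$
$$s_j(A1_{U'})=s_j(1_{U'}A)\le s_j(1_UA1_{B^c})+\eta\le\sqrt v\,s_j(A)+2\eta.$$
Combining the two bounds proves the lemma. ∎

Write a permutation as the list $(x_1,\dots,x_n)$ of card positions. Let $\sigma_{ij}$ be the operator that exchanges $x_i$ and $x_j$, with $\sigma_{ii}=I$. Put $U_i=V\setminus\{x_1,\dots,x_{i-1}\}$, and define
$$H_i=\sum_{j\ge i}A_{U_i'}(x_i,x_j)\,\sigma_{ij}.$$
These operators are self-adjoint, since $\sigma_{ij}$ preserves $U_i$ for $j\ge i$.

**Lemma 6.** *For $\theta_1,\dots,\theta_n\ge0$,*
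$$\operatorname{Tr}\exp\Big(\sum_i\theta_iH_i\Big)\le\prod_{i=1}^n\ \max_{|U|=n-i+1}\operatorname{Tr}_{\ell^2(U)}e^{\theta_iA_{U'}}.$$

*Proof.* The operator $H_i$ applies the transposition $(x_i\,y)$ with weight $A_{U_i'}(x_i,y)$. So $\sum_{i\le k}\theta_iH_i$ acts on functions of the first $k$ cards. Call this matrix $M_k$, with $M_0=0$.

Decompose into blocks indexed by $\mathbf u=(x_1,\dots,x_{k-1})$. Each block is $\ell^2(U)$, where $U$ is the complement of $\mathbf u$. Then $M_k=N+\theta_kH_k$, where $H_k$ is block diagonal with blocks $A_{U'}$.

The block $N(\mathbf u,\mathbf u')$ is a nonnegative combination of bijection matrices, with total weight $M_{k-1}(\mathbf u,\mathbf u')$. Expanding the exponential gives
$$\|e^{N/\ell}(\mathbf u,\mathbf u')\|_{\rm op}\le e^{M_{k-1}/\ell}(\mathbf u,\mathbf u').$$

Expand $\operatorname{Tr}(e^{N/\ell}e^{\theta_kH_k/\ell})^\ell$ over closed sequences of blocks. In each term apply Hölder's inequality, using the Schatten $\ell$-norm on each of the $\ell$ diagonal factors. The total is at most
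$$\operatorname{Tr}e^{M_{k-1}}\cdot\max_U\operatorname{Tr}_{\ell^2(U)}e^{\theta_kA_{U'}}.$$
As $\ell\to\infty$, the Lie product formula shows that this bounds $\operatorname{Tr}e^{M_k}$. Induction on $k$ finishes the proof. ∎

*Proof of Proposition 4.* Let $\mathcal Z=\operatorname{Tr}e^{-\beta L_P}$, $\Omega=e^{-\beta L_P}/\mathcal Z$ and $\mathsf S=-\operatorname{Tr}\Omega\log\Omega$. Then $\log\mathcal Z=\mathsf S-\beta\operatorname{Tr}(\Omega L_P)$.

The diagonal entries of $\Omega$ equal $1/n!$, and all its entries lie in $[0,1/n!]$. So for every function $\varphi\ge0$ on $S_n$,
$$0\le\operatorname{Tr}(\Omega\,\varphi\,\sigma_{ij})\le\mathbb E_{\rm unif}\varphi.\tag{17}$$
Since $\Omega$ commutes with relabelling the cards, the number
$$u=(n-1)\operatorname{Tr}\big(\Omega A(x_i,x_j)\sigma_{ij}\big)$$
is the same for all $i\ne j$. By (17), $0\le u\le1-b$. Moreover,
$$\operatorname{Tr}(\Omega L_P)=\tfrac n2(1-b-u)-\tfrac12\operatorname{Tr}A=\tfrac n2(1-b-u)-o(n).$$

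Fix $\delta\in(0,1)$, and apply Lemma 5 with $\eta=\delta^2$. Put $m=\lfloor(1-\delta)n\rfloor$ and $v_i=(n-i+1)/n$, so that $v_i\ge\delta$ for $i\le m$.

Under the uniform law, $U_i$ is a uniform set of its size and $x_i$ is uniform in it. By (17), uniformly in $i\le m$,
$$\operatorname{Tr}(\Omega H_i)\ge\frac{n-i}{n-1}\,u-\frac{2\,\mathbb E|U_i\setminus U_i'|}{v_in}=v_iu-o(1).$$

Set $\theta_i=\beta/(2v_i)$ for $i\le m$, and $\theta_i=0$ otherwise. Let $H=\sum_i\theta_iH_i$. Then $\operatorname{Tr}(\Omega H)\ge\beta mu/2-o(n\log n)$. The Gibbs variational principle states that $\mathsf S+\operatorname{Tr}(\Omega H)\le\log\operatorname{Tr}e^H$. Using $1-b-u\ge0$, we obtain
$$\log\mathcal Z\le\log\operatorname{Tr}e^H-\tfrac12\beta m(1-b)+o(n\log n).\tag{18}$$

Now apply Lemma 6. Each factor with $i>m$ is at most $n$. By Lemma 5, each factor with $i\le m$ is at most
$$e^{3\eta\theta_i}\sum_je^{\beta s_j(A)/2}\le2e^{3\beta\delta/2}\operatorname{Tr}e^{\beta A/2}.$$
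Here we used $\operatorname{Tr}e^{-\beta A/2}\le\operatorname{Tr}e^{\beta A/2}$, which holds because $A$ has nonnegative entries. Since $I-P=(1-b)I-A$, inequality (18) becomes
$$\log\mathcal Z\le m\log\operatorname{Tr}e^{-\beta(I-P)/2}+(O(\delta)+o(1))\,n\log n.$$
The trace on the right is at least $1$, and $\delta$ is arbitrary. ∎

## 7. Proof of Theorem C

Fix $\varepsilon,\varepsilon_0\in(0,1/2)$. Take $t_\varepsilon,\tau,\beta,\rho$ from Corollary 3, and put $s=\varepsilon t_*$. By Theorem A, for every function $g$ on $S_n$,
$$\|e^{-sL}\Pi_kg\|_2^2\le n^{-c\varepsilon k}\|\Pi_kg\|_2^2.\tag{19}$$

### 7.1 The lower bound

Let $t=(1-\varepsilon)t_*$, and define
$$\ell_x(y)=\sqrt{np_t(x,y)},\qquad\alpha_x=\frac1n\sum_y\ell_x(y),\qquad R(\pi)=\prod_x\ell_x(\pi(x))^{1/2}.$$
Lemma 1(a), applied at time $t$ and in the limit of infinite time, gives
$$\mathbb E\,R(\pi_t)^{-1}\le\prod_x\alpha_x^{1/2},\qquad\mathbb E_{\rm unif}R\le\prod_x\alpha_x^{1/2}.$$
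Testing the event $\{R\ge1\}$ shows that $d(t)\ge1-2\prod_x\alpha_x^{1/2}$.

Put
$$X=\frac1n\sum_{x,y}(np_t(x,y)-1)^2=nZ(2t)\ge e^{2\varepsilon\gamma t_*}\ge n^\varepsilon.$$
The matrix $p_t-J$ is positive semidefinite. So homogeneity and Cauchy–Schwarz give $|np_t(x,y)-1|\le KZ(t)\le K\sqrt X$. Therefore
$$\sum_x(1-\alpha_x)=\frac1{2n}\sum_{x,y}\frac{(np_t(x,y)-1)^2}{(\ell_x(y)+1)^2}\ge\frac X{8+4K\sqrt X}\to\infty.$$
Thus
$$d((1-\varepsilon)t_*)\to1.\tag{20}$$

### 7.2 The diffuse case

By Corollary 3 and Cauchy–Schwarz, $\widetilde Z(\beta/2)\le(n\widetilde Z(\beta))^{1/2}\le\sqrt2$. So (1) and Proposition 4 give
$$\|f_{t_\varepsilon}\|_2^2\le\operatorname{Tr}e^{-\beta L_{p_\tau}}\le n^{o(n)}.$$
Use Corollary 3 for the levels up to $\rho n$, and (19) for the rest. This yields
$$\|f_{t_\varepsilon+s}-1\|_2^2\le o(1)+n^{o(n)-c\varepsilon\rho n}\to0.$$
With (20), this proves cutoff at $t_*$.

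### 7.3 Concentration in the remaining case

It suffices to prove cutoff along a further subsequence of any given subsequence. If $\max_xp_{\eta/\gamma}(x,x)\to0$ for every $\eta>0$, the sequence is diffuse with $b=0$, and we are done. So we may assume that $\max_xp_{\eta_0/\gamma}(x,x)$ stays bounded below for some $\eta_0>0$. Homogeneity then gives
$$\min_xp_{\eta_0/\gamma}(x,x)\ge n^{-o(1)}.\tag{21}$$

**Lemma 7.** *Assume (21), and let $t=O(\gamma^{-1}\log n)$. Let $F:S_n\to\mathbb R$ change by at most $1$ under every transposition. For $r=n/(10\log n)$,*
$$\mathbb P\big(|F(\pi_t)-\mathbb EF(\pi_t)|\ge r\big)\le\exp(-n^{1-o(1)}).$$

*Proof.* Let $m(t)$ be the probability that two independent stationary walkers meet by time $t$. Put $t'=\eta_0/(2\gamma)$. Their expected time together during $[0,t+t']$ is $(t+t')/n$. After a meeting at $x$, their expected time together in the next $t'$ units is
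$$\int_0^{t'}p_{2u}(x,x)\,du\ge t'p_{2t'}(x,x).$$
By (21), $m(t)\le n^{-1+o(1)}$.

Let $q_u(x,y)$ be the probability that independent walkers from $x$ and $y$ have not met by time $u$. Couple two decks that differ by $(xy)$ using the same clocks, except on the edge currently joining the two discrepancies, where they use independent clocks. The discrepancies move as independent walkers until they meet, and then the decks agree. So $e^{-uL}F$ changes by at most $q_u(x,y)$ under $(xy)$.

The function $q_u$ vanishes on the diagonal and solves $\partial_uq_u=-(\Delta\otimes I+I\otimes\Delta)q_u$ off it. Keeping only the edges incident to the diagonal in its Dirichlet form gives
$$-\frac d{du}\sum_{x,y}q_u(x,y)^2\ge8\sum_{x<y}w_{xy}q_u(x,y)^2.$$

The martingale $(e^{-(t-u)L}F)(\pi_u)$, $u\le t$, has jumps at most $1$. Its predictable quadratic variation is at most
$$v:=\int_0^t\sum_{x<y}w_{xy}q_u(x,y)^2\,du\le\frac18\sum_{x\ne y}\big(1-q_t(x,y)^2\big)\le\frac{n^2m(t)}4\le n^{1+o(1)}.$$
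Freedman's martingale inequality bounds the required probability by $2\exp(-r^2/(2v+2r))$. ∎

### 7.4 Completing the proof

Let $t=\max\{t_{\rm mix}(1-\varepsilon_0),t_\varepsilon\}$. By (9), $t=O(\gamma^{-1}\log n)$. We show that $d(t+s)\to0$.

First we remove the permutations of very large density, using the blowing-up argument of Ahlswede, Gács and Körner [AGK]. Let $B=\{f_t>e^n\}$. Its uniform measure is at most $e^{-n}$.

If $B$ is nonempty, let $F$ be the transposition distance to $B$. The uniform measure of $\{F\le2r\}$ is at most $e^{-n}n^{4r}=e^{-0.6n}$. Since $d(t)\le1-\varepsilon_0$,
$$\mathbb P(F(\pi_t)>2r)\ge\varepsilon_0-o(1).$$
Lemma 7 forces $\mathbb EF(\pi_t)\ge r$. A second application of Lemma 7 then gives
$$\mathbb P(\pi_t\in B)\le\exp(-n^{1-o(1)}).\tag{22}$$
This also holds if $B$ is empty.

Write $f_t=g+h$ with $h=f_t1_B$. Put $a=c\varepsilon/2$ and $k_0=n^{1-a}$. We bound $e^{-sL}g$ on three ranges of levels.

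* **Levels $1\le k\le k_0$.** The projection of the density of a point mass onto the levels up to $k_0$ has squared norm equal to their dimension. This is at most $en^{2k_0}$. By (22),
$$\|\Pi_{\le k_0}h\|_2\le\sqrt e\,n^{k_0}\|h\|_1\to0.$$
By Corollary 3, these levels of $g=f_t-h$ have total norm $o(1)$.

* **Levels $k_0<k\le\rho n$.** Use (2), the inequality $0\le g\le f_t$, and Corollary 3:
$$\|\Pi_kg\|_2^2\le\sum_{|D|=n-k}\|E_Df_t\|_2^2\le\binom nk\|\Pi_{\le k}f_t\|_2^2\le2(en^a)^k.$$
By (19), their total squared norm after time $s$ is at most $2\sum_{k\ge1}(en^{-a})^k=o(1)$.

* **Levels $k>\rho n$.** Since $\|g\|_2^2\le e^n$, (19) bounds their total squared norm after time $s$ by $e^nn^{-c\varepsilon\rho n}=o(1)$.

As $\|h\|_1\to0$, it follows that $d(t+s)\to0$. Hence, for large $n$,
$$t_{\rm mix}(\varepsilon_0)\le\max\{t_{\rm mix}(1-\varepsilon_0),(1+\varepsilon)t_*\}+\varepsilon t_*.$$
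By (20), $t_{\rm mix}(1-\varepsilon_0)\ge(1-\varepsilon)t_*$ for large $n$. So
$$\limsup\frac{t_{\rm mix}(\varepsilon_0)}{t_{\rm mix}(1-\varepsilon_0)}\le\frac{1+2\varepsilon}{1-\varepsilon}.$$
Letting $\varepsilon\to0$ completes the proof of Theorem C. ∎

## 8. Proof of Theorem D

Apply Proposition 2 to the weights $p_{\eta/\gamma}$, with $M=\max(2,e^T)$, and let $q\to\infty$. Then $z\to\exp(-T(1-e^{-\eta}))$. With (1), this gives, for $k=n-\lambda_1\le\rho n$,
$$e_w(\lambda)\ge\gamma k\,\frac{1-e^{-\eta}-T^{-1}\log25}{\eta}.$$
Choosing $\eta$ small and then $T$ large proves the first assertion.

*Upper bound for exclusion.* The functions on $m$-sets contain one copy of each $V_{(n-k,k)}$ with $k\le\min(m,n-m)$. Since $S_n$ acts transitively on $m$-sets, level $k$ of a point-mass density has squared norm $d_{(n-k,k)}\le\binom nk$. By the first assertion and Theorem A, the squared $L^2$ distance at time $t$ is at most
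$$\sum_{k\ge1}n^ke^{-2(1-\varepsilon)\gamma kt}+2^ne^{-2c\gamma\rho nt}.$$
For $\varepsilon<1/2$, this tends to $0$ at $t=(1+2\varepsilon)\frac{\log n}{2\gamma}$.

*Lower bound for exclusion.* We use Wilson's method [W], as in [HKS]. By vertex-transitivity, a standard Gaussian vector in the $\gamma$-eigenspace has identically distributed coordinates. Comparing its expected $\ell^1$ and $\ell^2$ norms gives an eigenvector $\phi$ with $\sum\phi^2=1$ and $\sum|\phi|\ge\sqrt{2n/\pi}$.

Start from the set $S$ on which $\phi$ takes its $m$ largest values. The ordered partial sums of $\phi$ are concave, vanish at $0$ and $n$, and have maximum $\frac12\sum|\phi|$. Hence $\sum_S\phi\ge n^{1/2-o(1)}$.

The statistic $\sum_{x\in\pi_tS}\phi(x)$ has mean $e^{-\gamma t}\sum_S\phi$, and mean zero at equilibrium. Its variance is at most $2$ at all times and at equilibrium, by applying (4) to the positive and negative parts of $\phi$. By Chebyshev's inequality, the distance tends to $1$ at time $(1-\varepsilon)\frac{\log n}{2\gamma}$. ∎
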